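# The optimal regularizing effect of non-isotropic degenerate diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Sobolev regularity gained by bounded kinetic solutions of $\partial_tu=\sum\partial^2_{x_jx_l}B_{jl}(u)$, where $B'=\sum_i\sigma_i\otimes\sigma_i$ with smooth $\sigma_i$. The dimension and the rank of $B'$ are arbitrary. If the derivatives of the $\sigma_i$ up to order $k$ span the space, then $u(t,\cdot)\in W^{s,1}_{loc}$ for all $s<1/k$. For the least such $k$ this exponent is optimal. For these coefficients, this proves the conjecture of Tadmor and Tao that non-degeneracy of order $\alpha$ yields a regularizing effect of order $2\alpha$.

## 1. Introduction

We consider solutions, with values in a compact interval $I$, of
$$\partial_tu-\sum_{j,l=1}^d\partial^2_{x_jx_l}B_{jl}(u)=0,\qquad b:=B'=\sum_{i=1}^r\sigma_i\otimes\sigma_i .\tag{1.1}$$
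The matrix $b(v)$ may be singular for every $v$. The linearizations about constants then have no smoothing in some direction, and regularity must come from the nonlinearity.

We use the kinetic solutions of Chen and Perthame [CP1], for which the Cauchy problem is well posed. Put $f=1_{v<u(t,x)}$, $\nu=\delta(v-u)=-\partial_vf$ and $X_i=\sigma_i(v)\cdot\nabla_x$. We call $u$ a *solution* in an open set if
$$X_if=G_i\nu,\qquad \mathcal Lf:=\partial_tf-\sum_iX_i^2f=\partial_vm,\qquad m\ge|G|^2\nu,\tag{1.2}$$
for some $G\in L^2_{loc}$ and some measure $m$ supported in $\{v\in I\}$. Formally $G_i=\sigma_i(u)\cdot\nabla u$. We call $G$ the *flux*.

Tadmor and Tao [TT] studied (1.1) under the non-degeneracy condition
$$\sup_{|\xi|=1}\big|\{v\in I:\langle b(v)\xi,\xi\rangle\le\delta\}\big|\lesssim\delta^\alpha .\tag{1.3}$$
By velocity averaging they obtained $W^{s,1}_{loc}$-regularity for $s<2\alpha/(\alpha+2)$, and for $s<2\alpha/(2\alpha+1)$ under a further hypothesis on $b'$. They conjectured [TT, §4.1] that for bounded data (1.3) gives the order $2\alpha$. This is the second-order counterpart of the conjecture of Lions, Perthame and Tadmor [LPT].

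Later work refined the averaging method. Gess [G] and Gess, Sauer and Tadmor [GST] reached the order $2\alpha/(1+\alpha)$ for the porous medium equation, with optimal integrability and with $L^1$ forcing. Anisotropic equations are treated in [G, EM], with smaller exponents. These arguments estimate $m$ through its weighted mass. For conservation laws, a bound on the mass is known not to give the regularity of entropy solutions [DW, GP].

Our hypothesis is
$$\operatorname{span}\{\sigma_i^{(j)}(v):1\le i\le r,\ 0\le j\le k\}=\mathbb R^d\quad\text{for all }v\in I.\tag{1.4}$$

**Theorem 1.1.** *Let $k\ge1$ and let $\sigma_i\in C^{k+1}(I)$ satisfy (1.4). Let $s<1/k$ and $(t_1,t_2)\times D\Subset\Omega$, with $D$ a ball. There is a constant $C$ such that every solution in $\Omega$ with values in $I$ satisfies*
$$\operatorname*{ess\,sup}_{t_1<t<t_2}\|u(t,\cdot)\|_{W^{s,1}(D)}\le C .$$
*If $k$ is the least integer for which (1.4) holds and $\Omega=(0,\infty)\times\mathbb R^d$, no such bound holds for $s>1/k$.*

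**Corollary 1.2.** *If $\sigma_i\in C^\infty(I)$ and (1.3) holds, then solutions gain $W^{s,1}_{loc}$-regularity of every order $s<2\alpha$.*

By Rellich's theorem on analytic diagonalization, this includes every $b$ that is analytic and nonnegative near $I$. Some smoothness is needed, as we show in Section 6. We do not treat convection, sources, unbounded solutions or the endpoint $s=1/k$.

The proof uses the sign of $m$ and is carried out in physical space. In Section 2 we introduce boxes of length $\ell$ on which $u$ oscillates by at most $\eta$. Their thinnest side is $\ell\eta^k$, so the theorem would follow if $\ell$ could mostly be taken of size one. In Section 3 we show that the dissipation in the $L^1$-contraction between translates of $u$ controls the oscillation of $G$. When it vanishes, $u$ can be rearranged into an ordered family of smoother solutions. Section 4 treats boxes where $G$ is nearly a nonzero constant; there a linear commutator estimate replaces the nonlinear effect. In Section 5 we count the remaining boxes, by induction on the directions in which $u$ is not yet known to have bounded variation. Section 6 concludes the proof and gives examples.

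Several tools are borrowed. Intrinsic scaling goes back to DiBenedetto [D], and was combined with De Giorgi's method for conservation laws by Silvestre [S]. Renormalizing a mollified kinetic function is the uniqueness method of [CP1]. Ordered families of solutions appear in Brenier [B]. The lifting and the use of nilpotent groups follow Rothschild and Stein [RS], and the counting is modelled on the stopping-time arguments of [DS].

## 2. Intrinsic scaling and compactness

### 2.1. Lifting and boxes

Let $y_l(v)\in\mathbb R^r$ list the $l$-th components of $\sigma_1,\dots,\sigma_r$. By (1.4), the $k$-jets of $y_1,\dots,y_d$ are independent at each $v$. These functions therefore solve a common system
$$y^{(k+1)}=\sum_{j\le k}C_j(v)y^{(j)}$$
with bounded matrices $C_j$, which we extend by zero outside $I$. Complete them to a basis of its solution space, which has dimension $n=r(k+1)$.

This produces vectors $\sigma_i(v)\in\mathbb R^n$, and $u$ remains a solution, independent of the added variables. The matrix $M(v)$ with columns $\sigma_i^{(j)}(v)/j!$ is now invertible. After affine changes of variables, $I=[0,1]$ and $M(0)=\mathrm{Id}$.

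Let $\Sigma(K)$ be the set of such $\sigma$ with $M(0)=\mathrm{Id}$ and $|C_j|\le K$. It is compact in $C^k_{loc}$. The only element of $\Sigma(0)$ is the *model* $\sigma_i(v)=\sum_{j=0}^kv^je_{ij}$. We write $x_{ij}$ for the coordinates, and
$$x_0=(x_{i0})_i,\qquad (S_\eta x)_{ij}=\eta^jx_{ij},\qquad E_J=\operatorname{span}\{e_{ij}:j>J\}.$$

Let $Q_a=(-a^2,a^2)\times(-a,a)^n$. A *unit solution* is a solution in $Q_1$, for some $\sigma\in\Sigma(K)$, whose values lie in an interval of length one containing $0$. All estimates are taken on compact subsets, with constants uniform over unit solutions.

The *box* $Q=Q(P,v;\ell,\eta)$, of *size* $(\ell,\eta)$, is the image of $Q_1$ under
$$(t,x)\mapsto P+(\ell^2t,\ \ell M(v)S_\eta x).$$
We write $aQ$ for the box with $\ell$ replaced by $a\ell$. In these coordinates, for $\eta\le1$, the function $u_Q=(u-v)/\eta$ is a solution with flux $\ell G/\eta$ and coefficients
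$$S_\eta^{-1}M(v)^{-1}\sigma(v+\eta\,\cdot)\in\Sigma(\eta K).$$
Boxes of $u_Q$ of size $(\rho,\zeta)$ are boxes of $u$ of size $(\rho\ell,\zeta\eta)$. We call $Q$ *admissible* if $u_Q$ is a unit solution.

Two admissible boxes of the same size that meet have $|v-v'|\le2\eta$, so each lies in a fixed dilate of the other. Choosing a maximal subfamily whose small dilates are disjoint gives the following.

**Covering property.** *Every family of admissible boxes of one size has a subfamily, splitting into boundedly many disjoint families, whose cores $\frac18Q$ contain all the centers.*

For $g\in\mathbb R^r$ put
$$m_g=m-2g\cdot G\nu+|g|^2\nu\ \ge\ |G-g|^2\nu .$$
Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $Q_{1/2}$ and supported in $Q_{3/4}$. For a unit solution define
$$\beta(u)^2=\min_g\int\chi\,dm_g,$$
and let $g(u)$ be the minimizer. For admissible $Q$ we write $\beta_Q=\beta(u_Q)$ and $g_Q=g(u_Q)$.

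### 2.2. First estimates

Testing (1.2) with $\psi(t,x)v$ and with $\psi(t,x)(v-\lambda)_+$, where $\psi\ge0$, gives $\int\psi\,dm\lesssim\|\psi\|_{C^2}$ and
$$\sup_t\int\psi(u-\lambda)_+^2dx+\iint\psi|G|^21_{u>\lambda}\lesssim\|\psi\|_{C^2}\,|\{u>\lambda\}\cap\operatorname{supp}\psi|.\tag{2.1}$$
In particular $\beta+|g|\lesssim1$. By Cauchy–Schwarz, disjoint admissible boxes of size $(\ell,\eta)$ in $Q_{1/2}$ satisfy
$$\sum|Q|(\beta_Q+|g_Q|)\lesssim\ell/\eta.\tag{2.2}$$

Next let $y=M(v)S_\delta z$ with $0<\delta\le1$. Let $D$ be a spatial cube and $D^+$ its $C|z|$-neighborhood. For a.e. $t$,
$$|\{x\in D:u(x)>v+\delta,\ u(x+y)\le v\}|\lesssim\frac{|z|}{\delta}\int_{D^+}|G|1_{v<u<v+\delta}.\tag{2.3}$$
To see this, take $v_l=v+\delta w_l$, where $w_0>\dots>w_k$ range over fixed separated subintervals of $(0,1)$ close to $0$. By scaling and Vandermonde's determinant, $y=\sum s_{il}\sigma_i(v_l)$ with $|s_{il}|\lesssim|z|$. Make these displacements in order of increasing $l$. The points leaving $\{u>v_l\}$ during one of them have measure at most $|s_{il}|\,|X_if(\cdot,v_l)|(D^+)$. Averaging in the $w_l$ gives (2.3).

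We say that $u$ has *modulus* $Ah^s$, where $A\ge1$, if $\|u(\cdot+y)-u\|_{L^1_{t,x}}\lesssim A|y|^s$ for spatial shifts $y$. Time shifts of length at most $h^2$ then cost $O(Ah^s)$ too, as one sees by mollifying (1.1) at scale $h$.

**Lemma 2.1.** *Unit solutions have modulus $h^{1/(k+1)}$ and form a compact set in $L^1_{loc}$. When the solutions and coefficients converge, so do $\beta$ and $g$. The convergence is locally uniform on any open set where the limit is continuous.*

*Proof.* Integrating (2.3) in $v$ bounds the cost of a shift by $C(\delta+|y|\delta^{-k})$. This gives the modulus, and hence compactness. The relations (1.2) pass to the limit, by weak convergence of the fluxes and lower semicontinuity. They also express $\int\chi\,dm$ and $\int\chi G$ as integrals of continuous functions of $u$.

For the last claim it suffices to show that $u\le\lambda+\delta$ on $Q_{1/2}$ whenever $|\{u>\lambda\}|$ is small in terms of $\delta$. Let $\lambda_j=\lambda+\delta(1-2^{-j})$ and $A_j=\{u>\lambda_j\}\cap Q_{(1+2^{-j})/2}$. By (2.1), with $C=C(\delta)$,
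$$\sup_t|A_j(t)|+\int_{A_j}|G|\le C^j|A_{j-1}|.$$
Average (2.3) over $y$ in a ball of volume $2C^j|A_{j-1}|$. For each $x$, at least half of these $y$ have $u(x+y)\le\lambda_j$. Hence $|A_{j+1}|\le C_*^j|A_{j-1}|^{1+1/n}$, provided $|A_{j-1}|\le C_*^{-j}$. If $|A_0|$ is small, De Giorgi's iteration gives $|A_j|\to0$. The same argument applies to $-u$. ∎

**Lemma 2.2.** *If $c>0$ is small enough, then for every $\tau\in(0,1)$ there is $g_0>0$ with the following property. If $\beta(u),|g(u)|\le g_0$ and the origin is a Lebesgue point with $u(0)=0$, then $Q(0,0;c,\tau)$ is admissible.*

*Proof.* Suppose $G=0$ in $Q_{1/2}$. Then $u_t=\sum\operatorname{div}(\sigma_i(u)G_i)=0$, and $u$ is continuous by (2.3). If $u(0)=0$, then (2.3) with $v=-2\delta$ and $v=\delta$ gives $|u(S_\delta z)|\le2\delta$ for $|z|\le c'$. Take $\delta=\tau/8$. The oscillation on $Q(0,0;c,\tau)$ is then at most $\tau/2$, with $c$ independent of $\tau$. The general case follows by contradiction from Lemma 2.1. ∎

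## 3. The dissipation between translates

### 3.1. A renormalization identity

Let $\varphi(t,x,v)$ be a smooth probability kernel. Put
$$F=\varphi*f,\quad\bar\nu=\varphi*\nu,\quad \mathbf j=\varphi*(G\nu),\quad\bar m=\varphi*m,\quad\mathcal K=\bar m\bar\nu-|\mathbf j|^2 .$$
With $\bar G=\mathbf j/\bar\nu$, we have
$$\mathcal K=\bar\nu\,(\varphi*m_g)\big|_{g=\bar G}\ge0.\tag{3.1}$$
Let $d_i=\sigma_i(v)-\sigma_i(v')$, where $v'$ is the integration variable in the convolution. The commutators are
$$\mathcal R_i=\int d_i\cdot\nabla\varphi\,f,\qquad\mathcal R_0=\sum_i\int (d_i\cdot\nabla)^2\varphi\,f .$$
Then $X_iF=\mathbf j_i+\mathcal R_i$ and $\mathcal LF=\partial_v\bar m-2\sum X_i\mathcal R_i+\mathcal R_0$. For $\Phi\in C^2$, evaluated at $F$, the chain rule gives
$$\mathcal L\Phi(F)=\partial_v(\Phi'\bar m)+\Phi''\Big(\mathcal K+\sum_{i\ge1}\mathcal R_i^2\Big)-2\sum_{i\ge1}X_i(\Phi'\mathcal R_i)+\Phi'\mathcal R_0.\tag{3.2}$$

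For a compactly supported probability measure $\mu$ on $\mathbb R^n$, define
$$\kappa_\mu=-\tfrac12\int\mathcal L\big[(\mu*f)(1-\mu*f)\big]dv .$$
Let $\varphi_\epsilon$ be $\mu$ mollified at scale $\epsilon$ in $(t,x)$ and $\epsilon^3$ in $v$. The commutators tend to zero uniformly, so (3.2) gives $\int\mathcal K_\epsilon\,dv\to\kappa_\mu$. Thus $\kappa_\mu\ge0$. If $u$ has modulus $Ah^s$ and $\mu$ is supported in $|y|\le h$, then $\kappa_\mu$ has local mass $O(Ah^s)$.

### 3.2. The oscillation of the flux

**Lemma 3.1.** *Let $u$ have modulus $Ah^s$, $0<s<1$. Let $\varphi$ be a product kernel of scale $h$ in $(x,v)$ and of scale at most $h^2$ in $t$. Then*
$$\int\mathcal K+\int\sqrt{\mathcal K}\lesssim Ah^s\log(1/h).\tag{3.3}$$
*Consequently, for $0<\delta<s$, disjoint admissible boxes of size $(\ell,\eta)$ in $Q_{1/2}$ satisfy*
$$\sum|Q|\beta_Q\lesssim A\,\frac\ell\eta\,\max(\ell,\eta)^{s-\delta}.\tag{3.4}$$

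*Proof.* Let $q=F(1-F)+h$. On a bounded range of $v$, the integrals of $q$ and of the $|\mathcal R_i|$ are $O(Ah^s)$. For the commutators this holds because the derivatives of $\varphi$ have mean zero in $x$.

Choose $\Phi''=-1/q$ with $\Phi(0)=\Phi(1)=0$. Then $|\Phi'|\lesssim\log(1/h)$ and $\Phi\lesssim q\log(1/h)$. Testing (3.2) with a cutoff gives $\int\mathcal K/q\lesssim Ah^s\log(1/h)$. Now (3.3) follows from $q\lesssim1$ and Cauchy–Schwarz.

For (3.4), take $h=C\max(\ell,\eta)$ and time scale $h^2$. By (2.2) we may assume that $h$ is small. Over an admissible box with center $(P,v)$, both $\nu$ and $m$ are supported within $\eta$ of $v$. So (3.1) and Cauchy–Schwarz give
$$\sqrt{\mathcal K}\gtrsim h^{-n-3}\sum|Q|\,\frac\eta\ell\,\beta_Q,$$
where the sum is over boxes centered within a small multiple of the kernel scale. Integrate and use (3.3). ∎

### 3.3. Rearrangement into ordered solutions

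**Lemma 3.2.** *Suppose $\kappa_\mu=0$ in an open set, and let $U^\vartheta=\sup\{v:\mu*f>\vartheta\}$ for $0<\vartheta<1$. For a.e. $\vartheta$, $U^\vartheta$ is a solution there, with a flux $G^\vartheta$. For a.e. $P$, the law of $(U^\vartheta,G^\vartheta)(P)$ under $d\vartheta$ equals the law of $(u,G)(P-y)$ under $d\mu(y)$.*

*Proof.* Use the kernels $\varphi_\epsilon$, so that $\mathcal K_\epsilon\to0$ in $L^1_{loc}$. The quantiles $U^\vartheta_\epsilon$ of $F_\epsilon$ converge to $U^\vartheta$ in $L^1(dP\,d\vartheta)$ and have law $\bar\nu\,dv$. The functions $G_\epsilon^\vartheta=\bar G(P,U^\vartheta_\epsilon)$ are bounded in $L^2$, since $|\bar G|^2\bar\nu\le\bar m$. Along a subsequence they generate a Young measure. Call its mean $G^\vartheta$ and its variance $\mathcal V^\vartheta$.

Let $\Phi$ be nondecreasing with $\Phi(0)=0$, so that $\Phi(F)=\int\Phi'(\vartheta)1_{F>\vartheta}\,d\vartheta$. Pass to the limit in (3.2) and in $X_i\Phi(F)=\Phi'(\mathbf j_i+\mathcal R_i)$. Since $\Phi'\ge0$ is arbitrary, (1.2) holds for a.e. $U^\vartheta$, with
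$$m^\vartheta\ge(|G^\vartheta|^2+\mathcal V^\vartheta)\nu^\vartheta .$$

Suppose $\mathcal V^\vartheta\ge a>0$ on a compact set $A'$. The quantity $\mathcal K$ formed from the solution $U^\vartheta$ is then at least $a(\varphi*(1_{A'}\nu^\vartheta))^2$. Letting $h\to0$ in (3.3) gives $|A'|=0$. Hence $G^\vartheta_\epsilon\to G^\vartheta$ in measure.

Finally, (3.1) gives
$$\iint\varphi_\epsilon(P-P',v-u(P'))\,|G(P')-\bar G(P,v)|\,dP'dv\le\int\sqrt{\mathcal K_\epsilon}\,dv\to0$$
in $L^1_{loc}$. So for bounded Lipschitz $\Psi$, the functions $\int\Psi(U^\vartheta_\epsilon,G^\vartheta_\epsilon)d\vartheta$ and $\varphi_\epsilon*\Psi(u,G)$ have the same limit. ∎

## 4. Solutions with nearly constant flux

Write $X_i^{(j)}=\sigma_i^{(j)}(v)\cdot\nabla$. For $g\in\mathbb R^r$ put
$$Y_i=X_i+g_i\partial_v,\qquad Y_0=\partial_t-\sum_ig_iX_i'.$$
Substituting $m=m_g+2\sum g_iX_if+|g|^2\partial_vf$ in (1.2) gives
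$$Y_if=h_i:=(G_i-g_i)\nu,\qquad Y_0f=\sum_{i=1}^rY_ih_i+\partial_vm_g.\tag{4.1}$$
The model is invariant under rotations in the index $i$, so there we may assume $g=(|g|,0,\dots,0)$. Then
$$[Y_1,Y_0]=-|g|^2X_1'',\qquad [Y_1,X_i^{(j)}]=|g|X_i^{(j+1)}.\tag{4.2}$$
If $g\ne0$, the $Y$'s therefore generate every $X_i^{(j)}$ with $j\ge2$.

**Lemma 4.1.** *Let $u$ be a unit solution of the model with $G\equiv g$ in an open set. Then $m_g=0$ there. If $g\neq0$, then $u$ is locally Lipschitz there, with a uniform constant.*

*Proof.* If $g=0$, then $\partial_tf=X_if=0$, so $m=0$.

Otherwise, the flow of $Y_1$ preserves $f$ and commutes with spatial translations. Transporting $X_if=g_i\nu$ along it gives, for $|a|\le c'$,
$$\sigma_1(v+a|g|)\cdot\nabla f\ge0,\qquad\sigma_i(v+a|g|)\cdot\nabla f=0\quad(i\ge2).\tag{4.3}$$
These vectors span $\mathbb R^n$, so $\nabla u$ is a measure. Since $u_t=|g|\operatorname{div}\sigma_1(u)$, we have $u\in BV_{loc}$.

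The spatial normal to a jump would be orthogonal to all $\sigma_i(v)$ with $v$ between the traces, because $X_if=g_i\nu$. It would therefore vanish, and the equation excludes such jumps. The $BV$ chain rule now gives $Y_0f=0$, and $m_g=0$ follows from (4.1).

By (4.2) and (4.3), $X_i^{(j)}f=0$ unless $i=1$ and $j\le1$. Then (4.3) reads $\nu+aX_1'f\ge0$. Thus $|\nabla_{t,x}f|\lesssim\nu$. ∎

**Lemma 4.2.** *Let $u$ be a unit solution with $\sigma\in\Sigma(\eta K)$, with modulus $Ah^s$, and with $|g(u)|\ge g_1>0$. For $y\in E_1$ with $|y|\le1/8$,*
$$\|u(\cdot+y)-u\|_{L^1(Q_{1/4})}\le C(g_1)\,(\beta(u)+A\eta^s).$$

*Proof.* We may assume that $\lambda=\beta+A\eta^s$ is small. Let $\tilde f$ be $f$ mollified in $x$ at scale $\eta$. Then $\|\tilde f-f\|_1+\eta\|\nabla\tilde f\|_1\lesssim\lambda$.

On $Q_{1/2}$, $h_i$ has mass $O(\beta)$ and $m_g$ has mass at most $\beta^2$. Also $\sigma$ is within $O(\eta)$ of the model in $C^1$. We may therefore use the model fields in the mollified (4.1), at a cost $O(\lambda)$. Add the field $Y_{r+1}=\lambda\partial_v$. We obtain
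$$\|Y_i\tilde f\|\lesssim\lambda\quad(1\le i\le r+1),\qquad Y_0\tilde f=\sum_{i=1}^{r+1}Y_i\tilde h_i+\tilde h_0,\qquad\|\tilde h_i\|\lesssim\lambda,\tag{4.4}$$
in local mass norms. Here $\tilde h_{r+1}$ is the mollification of $m_g/\lambda$.

These fields define a volume-preserving right action of a free nilpotent group of step $k+1$. Give $Y_0$ weight two and the other generators weight one. For a test function $\Psi$ supported near the identity, let $T_\Psi\tilde f(Z)=\int\Psi(\mathsf g)\tilde f(Z\cdot\mathsf g)\,d\mathsf g$. Let $\Psi_a$ be its $L^1$-normalized dilates.

If $\Psi$ has mean zero, it is a divergence. Expanding the left-invariant fields into commutators gives $\Psi=\sum_{i\ge0}Y_i\Psi^i$. Integration by parts and (4.4) then yield $\|T_{\Psi_a}\tilde f\|_1\lesssim a\lambda$ for $a\le1$.

Fix $\Theta$ of integral one. Since $a\partial_a\Theta_a$ is the dilate of a function of mean zero, integrating in $a$ gives $\|T_\Theta\tilde f-\tilde f\|_1\lesssim\lambda$. For $Y$ in the Lie algebra, $YT_\Theta=T_\Psi$ with $\Psi$ of mean zero. Hence $\|X_i^{(j)}T_\Theta\tilde f\|_1\lesssim\lambda$ for $j\ge2$. These fields span $E_1$, and the lemma follows. ∎

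## 5. The regularizing effect

Let $\mathcal C_k$ be the class of all unit solutions, and put $\Lambda=0$ on it. For $1\le J<k$, let $\mathcal C_J$ consist of the unit solutions of the model with
$$\Lambda=|\nabla_{E_J}u|(Q_1)<\infty .$$
Each class is preserved by $u\mapsto u_Q$. Writing $\Lambda_Q=\Lambda(u_Q)$, disjoint admissible boxes of size $(\ell,\eta)$ satisfy
$$\sum|Q|\Lambda_Q\lesssim\ell\eta^J\Lambda.\tag{5.1}$$

Call $P=(t,x)$ *$(\ell,\eta,\varepsilon)$-exceptional* if $|G(P)|\le\eta/\ell$ and the inequality
$$|u(t',x')-u(P)-G(P)\cdot(x_0'-x_0)|\le\varepsilon\eta\tag{5.2}$$
does not hold a.e. in $Q(P,u(P);\ell,\eta)$.

**Proposition 5.1.** *Let $u\in\mathcal C_J$.*

$(R_J)$ *For every $s<1/J$, $u$ has modulus $(1+\Lambda)h^s$.*

$(T_J)$ *Let $J<k$, $\theta<1/J$ and $\gamma,\varepsilon>0$. For $\ell,\eta\le1$, the $(\ell,\eta,\varepsilon)$-exceptional points in a compact set have measure $\lesssim(1+\Lambda)\ell^\theta\eta^{-\gamma}$.*

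By translation and parabolic scaling it suffices to prove both statements on $Q_{1/4}$. We prove $(R_1)$ directly, and the rest by induction on $J$.

### 5.1. Proof of $(R_1)$

Suppose $u$ has modulus $Ah^s$ with $A=1+\Lambda$. Let $\phi_h(z)$ and $\varrho_h(v)$ be normalized bumps of scale $h$, and let $\psi$ be a cutoff. Write $u^z=u(\cdot-z)$, and similarly $G^z$ and $f^z$.

The quantity $2\mathcal K$ dominates the double average of $|G(P)-G(P')|^2$. Letting the time scale tend to zero in (3.3), and using Cauchy–Schwarz, we get
$$\iint\psi|\phi_h|\,\varrho_h(u-u^z)\,|G-G^z|\lesssim\Xi:=Ah^{(s-1)/2}\log(1/h).$$
Put $\mathbf d(v)=\iint\psi\,f\,(1-f^z)\nabla\phi_h(z)\,dP\,dz$. We claim that for Lipschitz $a(v)$,
$$\Big|\int a\,\sigma_i^{(j)}\cdot\mathbf d\,dv\Big|\lesssim\Xi.\tag{5.3}$$
For $j=0$ and $j\ge2$, integrate by parts in $z$ and use $\|G\|_1\lesssim1$ or the definition of $\Lambda$.

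For $j=1$, let $\mathsf s=a\sigma_i$. By (1.2),
$$\iint\varrho_h'(v-v')\big(\mathsf s(v)\cdot\nabla_x+\mathsf s(v')\cdot\nabla_{x'}\big)\big[f(x,v)(1-f(x',v'))\big]dv\,dv'=\varrho_h(u-u^z)\big(a(u)G_i-a(u^z)G_i^z\big),$$
where $z=x-x'$. Test this with $\psi(t,x)\phi_h(z)$. The right side is $O(\Xi)$, and the term containing $\nabla\psi$ is $O(1)$. The coefficient of $\psi\nabla\phi_h$ is $(\mathsf s(u)-\mathsf s(u^z))1_{u>u^z}+O(h)$. Hence $\int\mathsf s'\cdot\mathbf d\,dv=O(\Xi)$, which proves (5.3).

Since $M^{-1}$ is Lipschitz, $|\int\mathbf d\,dv|\lesssim\Xi$. The difference of two mollifiers of scales $h$ and $h/2$ is $h$ times a sum of derivatives of bumps of scale $h$. So the corresponding averages in $z$ of $\int\psi(u-u^z)_+$ differ by $O(h\Xi)$. Summing over dyadic scales gives every exponent below $(1+s)/2$. Iterating from Lemma 2.1 proves $(R_1)$. ∎

### 5.2. One step of the counting

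Fix $J$, and assume that $\mathcal C_J$ has modulus $(1+\Lambda)h^s$ for some $0<s<1/J$. If $J=1<k$, put $\theta=s$. If $J\ge2$, assume $(T_{J-1})$ and take $s<\theta<(1+s)/(J+1)$. Set
$$\gamma=1-J\theta,\qquad w(\ell,\eta)=\ell^\theta\eta^{-\gamma}.$$
Then $\gamma>0$ and $s+\gamma>\theta$. Fix $\theta_1\in(\theta,1/J)$ and $\gamma_1\in(0,\gamma)$.

Let $C_0$ be a large structural constant, and put $H=\ell\eta^J$. Let $\mu_H$ be a fixed smooth probability density, dilated to radius $H/C_0$. Let $e_H(P)$ be the average of $|u(P+z)-u(P)|$ over $z\in E$ with $|z|\le C_0H$. Here $E=E_J$ if $J\ge2$, and $E=E_0$ if $J=1$.

An admissible box of size $(\ell,\eta)$ is *$\omega$-good* if
$$\eta\le\omega,\qquad\Lambda_Q\le1,\qquad\int_Qe_H\le\omega\eta|Q|,$$
and, when $J\ge2$, also $\kappa_{\mu_H}(Q)\le\omega\eta\ell^{-2}|Q|$.

Disjoint admissible boxes in $Q_{1/2}$ with $\eta\le\omega$ that are not good have total volume
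$$\le C_\omega(1+\Lambda)\,w(\ell,\eta).\tag{5.4}$$
Indeed, the second condition is handled by (5.1). The third fails on a volume $\lesssim\Lambda H/\eta$ if $J\ge2$, and $\lesssim(1+\Lambda)H^s/\eta$ if $J=1$. The last fails on a volume $\lesssim\min\{1,(1+\Lambda)\ell^{2+s}\eta^{Js-1}\}$. Raise this bound to the power $\gamma/(1-Js)$, which lies between $1/(J+1)$ and $1$.

**Lemma 5.2.** *For every $\varepsilon_0>0$ there is $C_1$ with the following property. Given $(\rho,\zeta)\in(0,1]^2$, let $Q$ be $\omega$-good with $\omega$ small enough. Then disjoint admissible boxes in $\frac14Q$, of relative size $(\rho,\zeta)$ and with $\beta\ge\varepsilon_0$, have total volume at most $C_1\rho^{\theta_1}\zeta^{-\gamma_1}|Q|$.*

*Proof.* By Lemma 2.1 it suffices to prove the bound, with a uniform constant, for limits $u$ of the functions $u_Q$ as $\omega\to0$. These solve the model. Call the boxes to be counted *singular*.

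*The case $J=1$.* The condition on $e_H$ makes $u$ independent of the $E_0$ variables. So $u$ solves the heat equation in $(t,x_0)$, and $G=\nabla u$. On the inner part of a singular box, $|\nabla u|\lesssim\zeta/\rho$, and some component of $\nabla u$ oscillates by $\gtrsim\varepsilon_0\zeta/\rho$.

Fix $D>1/\gamma_1$. On cubes of side $R\sim\zeta^{1/D}$, approximate $\nabla u$ by polynomials of degree $D$, with error much smaller than $\varepsilon_0\zeta$. If $\rho\le R$, each singular box meets one of boundedly many level sets of a nonconstant polynomial.

By Wongkew's theorem [W], the $C\rho$-neighborhood of an algebraic hypersurface of bounded degree fills a fraction $O(\rho/R)$ of such a cube. The total volume is thus $O(\rho\zeta^{-1/D})$. This bound is trivial if $\rho>R$.

*The case $J\ge2$.* In the coordinates of $Q$, a vector in the support of $\mu_H$ has components $y_{ij}=O(\eta^{J-j}/C_0)$. Those with $j<J$ tend to zero. Deleting those with $j>J$ changes $\mu_H*f$ by $O(\omega)$ in $L^1$, by the condition on $e_H$.

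In the limit, therefore, $\kappa_\mu=0$ in $Q_{3/4}$, where $\mu$ has a uniformly smooth density on a small ball in $\operatorname{span}\{e_{iJ}\}$. Apply Lemma 3.2. By the coarea formula and $\Lambda_Q\le1$,
$$\int_0^1|\nabla_{E_{J-1}}U^\vartheta|(Q_{3/4})\,d\vartheta\lesssim1 .$$
So $(T_{J-1})$ applies to the solutions $U^\vartheta$.

By Lemmas 2.1 and 4.1 there is $\varepsilon_1>0$ such that $\beta<\varepsilon_0$ for any unit solution of the model whose flux is within $\varepsilon_1$ of a constant outside a fraction $\varepsilon_1$ of $Q_{7/8}$. Choose $A\ge1$ so that, for every unit solution, $|G|\le A$ outside a fraction $\varepsilon_1/2$ of $Q_{7/8}$.

Let $L$ be large and $\varepsilon$ small. By (2.2) we may assume that $LA\zeta\le1$, and we may also assume that $L\rho$ is small. Let $\mathcal E$ be the set of $(P,\vartheta)$ such that $P\in Q_{1/2}$ is $(L\rho,LA\zeta,\varepsilon)$-exceptional for $U^\vartheta$. Then $|\mathcal E|\lesssim\rho^{\theta_1}\zeta^{-\gamma_1}$.

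Call $(P,y)$ *matched* if $(u,G)(P)=(U^\vartheta,G^\vartheta)(P+y)$ for some $\vartheta$ with $(P+y,\vartheta)\notin\mathcal E$. By the equality of laws, the unmatched pairs with $P\in Q_{1/4}$ have $dP\,d\mu$-measure at most $|\mathcal E|$.

Let $Q'$ be admissible of size $(\rho,\zeta)$. Let $P_1,P_2\in Q'$ be matched for the same $y$, with $|G(P_i)|\le A\zeta/\rho$. The two corresponding functions $U^\vartheta$ are ordered. Both satisfy their expansion (5.2) on $Q(P_1+y,u(P_1);c'L\rho,LA\zeta)$. Testing the order at opposite sides of this box gives
$$|G(P_1)-G(P_2)|\lesssim A(L^{-1}+\varepsilon)\,\zeta/\rho .$$
Choose $L$ and $\varepsilon$ so that this difference is at most $\varepsilon_1\zeta/\rho$.

If $Q'$ is singular, it follows that for a.e. $y$ a fraction at least $\varepsilon_1/2$ of $\frac78Q'$ is unmatched. So the singular boxes have total volume $O(|\mathcal E|)$. ∎

### 5.3. Chains of boxes

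Fix $0<\delta<s$ with $6\delta\le s+\gamma-\theta$. Fix a small $c$ as in Lemma 2.2, and then $\tau\le c/2$ with $c^{-\theta}\tau^\gamma\le1/2$. Let $g_0$ be given by Lemma 2.2, and put $g_1=cg_0/2$.

To each Lebesgue point $P\in Q_{1/4}$ we attach a chain of nested admissible boxes
$$Q^p=Q(P,u(P);\ell_p,\eta_p)\subset Q_{1/2},\qquad\ell_p=c^{p+1},\qquad\eta_0=1 .$$
We set $\eta_{p+1}=\tau\eta_p$ if the resulting box is admissible, and then call step $p$ *calm*. Otherwise $\eta_{p+1}=\eta_p$. Since $c$ is small, if $P$ lies in the core of an admissible box $Q$ of size $(\ell_p,\eta_p)$, then its later boxes lie in $\frac14Q$.

Let $\varepsilon_0\le g_0$ be small. Call $Q^p$ *singular* if $p=0$ or $\beta_{Q^p}>\varepsilon_0$. Two consecutive non-singular boxes satisfy
$$\Big|g_{Q^{p+1}}-\frac{c\,\eta_p}{\eta_{p+1}}\,g_{Q^p}\Big|\le C_\tau\varepsilon_0 .$$

Suppose that step $p_1$ is not calm and that $Q^{p_1},\dots,Q^p$ are non-singular. At a step that is not calm, $|g|\ge g_0$ by Lemma 2.2. At a calm step, $|g|$ is multiplied by about $c/\tau\ge2$. Hence $g_1\le|g|\lesssim1$ along this stretch. The unscaled flux $\eta|g|/\ell$ changes by a factor $1+O(\varepsilon_0)$ at each step. For small $\varepsilon_0$, the size $(\rho,\zeta)$ of $Q^p$ relative to $Q^{p_1}$ therefore obeys
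$$\rho^{1+\delta}\lesssim\zeta\lesssim\rho^{1-\delta}.\tag{5.5}$$

Let $p_0\le p$ be the last singular index. We put $Q^p$ in $\mathcal Z_a$ if $p-p_0=a$ and all steps strictly between $p_0$ and $p$ are calm. Chain boxes lying in no $\mathcal Z_a$ are called *flat*; they have $|g_Q|\ge g_1$. Put $\beta^*_Q=\beta_Q$ for flat boxes and $\beta^*_Q=1$ otherwise.

**Lemma 5.3.** *Disjoint chain boxes of size $(\ell,\eta)$ satisfy*
$$\sum|Q|\beta_Q^*\lesssim(1+\Lambda)\,w(\ell,\eta).$$

*Proof.* Say that a family has *weight* at most $W$ if its disjoint subfamilies of each size $(\ell,\eta)$ have volume at most $Ww(\ell,\eta)$. Truncate all chains at some index. The weight $W$ of the singular boxes is then finite. We shall bound it independently of the truncation.

A box of $\mathcal Z_a$ lies in a singular box, with relative size $\rho=c^a$ and $\zeta\in\{\tau^a,\tau^{a-1}\}$. By the choice of $\tau$,
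$$\mathcal Z_a\text{ has weight }\lesssim2^{-a}W.\tag{5.6}$$

Next let $\mathcal P$ be a family of weight $W'$. Consider disjoint chain boxes of size $(\ell,\eta)$, lying $q\ge1$ steps below a member of $\mathcal P$, whose relative sizes satisfy (5.5). Apply the covering property to their ancestors, and (3.4) inside each selected ancestor. By (5.5) and the choice of $\delta$,
$$\frac\rho\zeta\max(\rho,\zeta)^{s-\delta}\lesssim\rho^{s-3\delta}\lesssim\rho^{2\delta}w(\rho,\zeta).$$
There are at most $q+1$ values of $\zeta$. Using (5.1), we obtain
$$\sum|Q|\beta_Q\lesssim c^{\delta q}(W'+\Lambda)\,w(\ell,\eta).\tag{5.7}$$

We now choose large integers $N$, then $N'$, and then a small $\omega$. Singular boxes with $p\le N'$ or $\eta>\omega\tau^{N'}$ have bounded weight, by (2.2). For any other singular box $Q^p$, let $p_0$ be the last singular index with $p_0\le p-N$.

*Case $p-p_0\le N'$.* Apply the covering property to the boxes $Q^{p_0}$. By (5.4), the selected boxes that are not good contribute weight $O(1+\Lambda)$. Take $\omega$ so small that Lemma 5.2 applies to the finitely many relative sizes that occur. The good boxes then contribute at most
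$$CC_1W\sum_{q\ge N}\sum_{j\ge0}c^{q(\theta_1-\theta)}\tau^{j(\gamma-\gamma_1)} .$$
The constants here do not depend on $N$, $N'$ or $\omega$. Fix $N$ so that this is at most $W/4$.

*Case $p-p_0>N'$.* Let $p_1$ be the first index in $(p_0,p-N]$ that is not calm, or $p_1=p-N$ if there is none. Put $q=p-p_1$. Then $Q^{p_1}\in\mathcal Z_a$ with $a>N'-q$, and (5.5) holds with constants depending on $N$. By (5.6) and (5.7), these boxes have weight at most
$$C_N\sum_qc^{\delta q}\big(\min(1,2^{q-N'})W+\Lambda\big)\le W/4+C_N'\Lambda,$$
if $N'$ is large.

Thus $W\le W/2+C(1+\Lambda)$. The lemma now follows from (5.6) for boxes that are not flat, and from (5.7) with $\mathcal P=\bigcup_a\mathcal Z_a$ for flat ones. ∎

For each size, let $\mathcal F(\ell,\eta)$ be the subfamily of chain boxes given by the covering property. Lemma 5.3 and (5.1) hold for it.

### 5.4. Proof of $(R_J)$ for $J\ge2$

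Let $h$ be small. Stop each chain at the last box with $\ell\eta^J\ge C_0h$. Only $O(\log(1/h))$ sizes occur, and each has $\ell\eta^J\sim h$. Fix one of them, and let $Q\in\mathcal F(\ell,\eta)$ have center $(P,v)$.

For $|y|\le h$ write $y=y'+z$, with $z\in E_J$ and $y'\in\operatorname{span}\{\sigma_i^{(j)}(v):j\le J\}$. In the coordinates of $Q$, the components of $y'$ are $O(\eta)$ for $j<J$, and $|y'|\le1/8$. If $Q$ is flat, use the modulus of $u_Q$ for the components $j<J$, and Lemma 4.2 for $j=J$. If it is not flat, use admissibility. This gives
$$\int_{\frac18Q}|u(\cdot+y')-u|\lesssim\eta|Q|\big(\beta^*_Q+1_{\rm flat}(1+\Lambda_Q)\eta^s\big).$$
By (2.2), the flat boxes have total volume $O(\min(1,\ell/\eta))$. The sum over $Q$ is therefore at most a constant times
$$(1+\Lambda)(\ell\eta^J)^\theta+\min(\ell,\eta)\,\eta^s\lesssim(1+\Lambda)h^\theta+h^{(1+s)/(J+1)} .$$
After averaging over $y$, the shifts $z$ contribute $\lesssim\int e_H\lesssim h\Lambda$.

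So the average of $\|u(\cdot+y)-u\|_1$ over $|y|\le h$ is $O((1+\Lambda)h^\theta\log(1/h))$. By the triangle inequality, the same holds for each such $y$. We have replaced $s$ by any exponent below $(1+s)/(J+1)$. Iterating from Lemma 2.1 approaches the fixed point $1/J$. ∎

### 5.5. Proof of $(T_J)$

By $(R_J)$, Lemma 5.3 holds with $\theta$ arbitrarily close to $1/J$, and hence with $\gamma$ arbitrarily small. It suffices to obtain (5.2) with $C\varepsilon$ in place of $\varepsilon$.

Take $L$ large in terms of $\varepsilon<1$, and assume as we may that $L\ell<c$. For each $P$, let $p$ be the first index with $\eta_p\le\varepsilon\eta$ or $\ell_p\le L\ell$. Then $P$ lies in the core of some $Q\in\mathcal F(\ell_p,\eta_p)$. Denote the flux of $u_Q$ by $\tilde G$. The box in (5.2) has relative size
$$\rho=\ell/\ell_p\le1/(cL),\qquad\zeta=\eta/\eta_p\le1/(\tau\varepsilon),$$
so it lies in $\frac14Q$.

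*Suppose $\eta_p\le\varepsilon\eta$.* Then $u$ oscillates by at most $\varepsilon\eta$ on $Q$, so (5.2) holds unless $|G(P)|>\varepsilon\eta/\ell$. In that event $|\tilde G(P)-g_Q|\ge1/(2\rho)$. This happens on a set of measure $O(\rho\beta_Q|Q|)$. Sum over $Q$ and over $\ell_p\ge\ell$, using $\theta<1$. The total is $O((1+\Lambda)w(\ell,\eta))$.

*Suppose $\eta_p>\varepsilon\eta$, so that $\rho\sim1/L$.* Discard $P$ if $\beta^*_Q>\varepsilon'$ or $|\tilde G(P)-g_Q|>\varepsilon'$. After summing over $\eta_p$, the discarded set has measure $O((1+\Lambda)w(\ell,\eta))$ for each fixed $\varepsilon'$.

For the remaining points $Q$ is flat. If $|G(P)|\le\eta/\ell$, then $\zeta\ge g_1\rho/2$. By Lemmas 2.1 and 4.1, as $\varepsilon'\to0$ the function $u_Q$ is uniformly within $o(1)$ on $Q_{1/4}$ of a Lipschitz solution with constant flux $g_Q+o(1)$.

For that solution, the derivative along the frozen vector $\sigma_i(u_Q(P))$ differs from $\tilde G_i(P)$ by $O(\rho)+o(1)$ on the box. The other spatial sides have length $O(\rho\zeta)$, and the time side has length $O(\rho^2)$. The rescaled error in (5.2) is thus at most $C_\varepsilon\rho\zeta+o(1)$. This is below $\varepsilon\zeta$ if $L$ is large and then $\varepsilon'$ is small. Proposition 5.1 is proved. ∎

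## 6. Optimality and examples

*Proof of Theorem 1.1.* After lifting and scaling, $(R_k)$ gives $\|u(\cdot+y)-u\|_{L^1_{t,x}}\lesssim|y|^s$ locally, for every $s<1/k$. For $\mu=\frac12(\delta_0+\delta_y)$, the inequality $\kappa_\mu\ge0$ is the local $L^1$-contraction between $u$ and its translate. It makes this bound uniform in time. Since $s<1/k$ is arbitrary, the $W^{s,1}$ estimate follows.

Now let $k$ be minimal. After a rotation, $b_{11}(v)\lesssim|v-v_0|^{2k}$ for some $v_0\in I$. Take an interval in $I$ of length $\delta$ containing $v_0$. Let $u$ be the periodic solution [CP2] whose initial datum equals the upper endpoint where $\sin(\pi x_1/h)>0$, and the lower endpoint elsewhere.

The mean value $a(t)$ of $u\sin(\pi x_1/h)$ satisfies $a(0)=\delta/\pi$ and $|a'|\lesssim\delta^{2k+1}h^{-2}$. If $\delta$ is a small multiple of $h^{1/k}$, then $a(t)\ge\delta/(2\pi)$ for $t\le t_2$. The mean of $|u(t,x+he_1)-u(t,x)|$ is at least $2a(t)\gtrsim h^{1/k}$. This excludes every $s>1/k$. ∎

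Oscillating waves give the analogous obstruction for conservation laws; see [CHJ].

*Proof of Corollary 1.2.* Let $k=\lfloor1/(2\alpha)\rfloor$. If (1.4) failed at $v_0$, some $\langle b(v)\xi,\xi\rangle$ would be $O(|v-v_0|^{2k+2})$. Then (1.3) would force $\alpha\le1/(2k+2)$, which is false. If $k\ge1$, apply Theorem 1.1, noting that $1/k\ge2\alpha$. If $k=0$, the equation is uniformly parabolic and $\nabla u\in L^2_{loc}$, so $u$ is smooth [LSU]. ∎

We end with three examples.

*Rank one.* For $r=1$ and $\sigma(v)=(1,v,\dots,v^{d-1})$, the optimal order is $1/(d-1)$. For the planar equation with $\sigma(v)=(1,v^k)$ and $0\in I$, which is of the type considered in [TT, §4.1], it is $1/k$. There the averaging estimates of [TT] give at most $1/(k+1)$.

*Anisotropic porous media.* Consider $u_t=\sum_j\partial_{x_j}^2u^{m_j}$ with odd integers $m_j$ and $\bar m=\max m_j\ge3$. Bounded solutions, which may change sign, gain every order below $2/(\bar m-1)$, and this is optimal. The order obtained in [G], where $L^1$ forcing is allowed, is $\frac2{\bar m}\frac{\min m_j-1}{\bar m-1}$.

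*Failure for coefficients of low smoothness.* The equation $u_t=(|u|^{p-1}u)_{xx}$ satisfies (1.3) with $\alpha=1/(p-1)$. Its dipole solution [V] is bounded and compactly supported at positive times, and behaves like $\operatorname{sgn}(x)|x|^{1/p}$ at the origin. It is therefore not in $W^{s,1}_{loc}$ for $s>1+1/p$. When $2<p<1+\sqrt2$, this threshold is less than $2\alpha$. So the smoothness hypothesis of Corollary 1.2 cannot simply be dropped.

## References

[B] Y. Brenier, *$L^2$ formulation of multidimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 193 (2009), 1–19.

[CP1] G.-Q. Chen and B. Perthame, *Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003), 645–668.

[CP2] G.-Q. Chen and B. Perthame, *Large-time behavior of periodic entropy solutions to anisotropic degenerate parabolic-hyperbolic equations*, Proc. Amer. Math. Soc. 137 (2009), 3003–3011.

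[CHJ] C. Cheverry, R. Harb and S. Junca, *Supercritical geometric optics for multidimensional scalar conservation laws*, arXiv:2610.35034.

[DS] G. David and S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, Amer. Math. Soc., 1993.

[DW] C. De Lellis and M. Westdickenberg, *On the optimality of velocity averaging lemmas*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003), 1075–1085.

[D] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[EM] M. Erceg and D. Mitrović, *Degenerate parabolic equations – compactness and regularity of solutions*, arXiv:2309.00691.

[G] B. Gess, *Optimal regularity for the porous medium equation*, J. Eur. Math. Soc. 23 (2021), 425–465.

[GST] B. Gess, J. Sauer and E. Tadmor, *Optimal regularity in time and space for the porous medium equation*, Anal. PDE 13 (2020), 2441–2480.

[GP] F. Golse and B. Perthame, *Optimal regularizing effect for scalar conservation laws*, Rev. Mat. Iberoam. 29 (2013), 1477–1504.

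[LSU] O. Ladyženskaja, V. Solonnikov and N. Ural'ceva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.

[LPT] P.-L. Lions, B. Perthame and E. Tadmor, *A kinetic formulation of multidimensional scalar conservation laws and related equations*, J. Amer. Math. Soc. 7 (1994), 169–191.

[RS] L. Rothschild and E. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976), 247–320.

[S] L. Silvestre, *Oscillation properties of scalar conservation laws*, Comm. Pure Appl. Math. 72 (2019), 1321–1348.

[TT] E. Tadmor and T. Tao, *Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs*, Comm. Pure Appl. Math. 60 (2007), 1488–1521.

[V] J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford Univ. Press, 2007.

[W] R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993), 177–184.
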